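# Learning One-Hidden-Layer ReLU Networks in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study PAC learning of a one-hidden-layer ReLU network $F(x)=\sum_{i=1}^k a_i\,\mathrm{ReLU}(\langle w_i,x\rangle)$ from standard Gaussian examples in $\mathbb R^d$. When the output weights $a_i$ have arbitrary signs, the best known running time for error $\epsilon$ is $(dk/\epsilon)^{O(k)}$, and an exponent linear in $k$ is necessary for correlational statistical query algorithms.

We give an algorithm that runs in time $(dk/\epsilon)^{O(k^{7/8})}$. It needs no separation, rank or sign assumptions. For $d$ and $1/\epsilon$ polynomial in $k$, it is the first algorithm for this problem that is subexponential in the width. We show that moments of order $o(k)$ expose all of the network except for a part lying in few dimensions. We then locate that part using Fourier moments of the label at very high frequencies.

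## 1 Introduction

Networks with one hidden layer are a basic test case for the theory of learning neural networks. In the standard formulation, there are unknown unit vectors $w_1,\dots,w_k\in\mathbb R^d$ and unknown reals $a_1,\dots,a_k$ with $\sum_i|a_i|\le1$. We receive independent examples $(x,F(x))$, where $x\sim\mathcal N(0,I)$ and
$$F(x)=\sum_{i=1}^k a_i\,\mathrm{ReLU}(\langle w_i,x\rangle).\tag{1}$$
The goal is to output $\widehat F$ with $\mathbb E[(\widehat F(x)-F(x))^2]\le\epsilon^2$.

Polynomially many examples suffice for this task, but its computational complexity has been hard to pin down. A sequence of works [CDGKM23, CN24, DK24] brought the running time to $(dk/\epsilon)^{O(k)}$, and there is a good reason why it stopped there. These algorithms see the data only through correlations $\mathbb E[F(x)\psi(x)]$. Neurons of opposite signs can cancel every such moment up to order $\Omega(k)$, and as a result any correlational statistical query (CSQ) algorithm has complexity $d^{\Omega(k)}$ [DKKZ20].

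Nonlinear functions of the label escape this lower bound. However, the known algorithms that use them take time exponential in $\mathrm{poly}(k/\epsilon)$ [CKM21, DIKR25], or exponential in the number of negative weights [LY26]. Diakonikolas and Kane [DK24] point out that no obstacle is known to a faster algorithm outside the CSQ model. Even for $d,1/\epsilon\le\mathrm{poly}(k)$, it has remained open whether time $2^{o(k)}$ is possible. In this paper we show that it is.

### 1.1 Our Contributions

**Theorem 1.1** (Informal, see Theorem 9.1). *Every network of the form (1) can be learned to error $\epsilon$, with high probability, using $(dk/\epsilon)^{O(k^{7/8})}$ examples and time.*

This improves the exponent of [DK24] in the same model. When $d,1/\epsilon\le\mathrm{poly}(k)$, the running time drops from $2^{\widetilde O(k)}$ to $2^{\widetilde O(k^{7/8})}$. The neurons may be arbitrarily close to one another and may cancel in any way.

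As in [DK24], the network has no biases and the hypothesis is improper. Ours is a network of width $O(k)$ plus a polynomial in $O(k^{5/8})$ linear forms. Our proof relies on homogeneity and on accurate labels, so it does not cover biases or label noise of constant variance. We do not claim that the exponent $7/8$ is optimal.

### 1.2 Related Work

**Positive weights.** When all $a_i\ge0$ there is no cancellation. Following [DKKZ20, DK20], this case was recently solved in polynomial time [DDWZ26, Zhe26]. We use two tools that appear in these recent papers: pruning a list of candidate neurons with high-degree Hermite tests, and rescaling a subspace by rejection sampling. Our Lemma 5.4 is the quadratic case of the small cover theorem of [DK20].

**Few negative weights.** The closest work is that of Liu and Yan [LY26], who learn networks with $r\ge1$ negative weights in time $2^{O(r^3)}(2/\epsilon)^{O(r^2)}\mathrm{poly}(d,k)$. Our algorithm has the same two stages as theirs. The first subtracts the neurons far from a low-dimensional subspace using a partition of unity, and the second grows a subspace one direction at a time. Their second stage also stretches the unknown directions, selects a scale by pigeonhole, counts sign patterns, differentiates in the scale, and applies Stein's identity.

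In [LY26] these steps are controlled by the span and the number of the negative neurons, which are of no use when $r=\Theta(k)$. Our main task is to find substitutes that need no sign information (Lemma 5.3, Theorem 6.2 and Lemma 8.4).

**Nonlinear statistics of the label.** Growing a subspace from second moments weighted by a function of the label is the method of [CKM21, DIKR25]. Those algorithms have a fixed polynomial dependence on $d$, which ours does not. High frequencies of the Fourier transform were used in [CLS20] to detect the narrow components of a univariate mixture, and Section 8 uses the same principle.

**Hardness.** Besides the CSQ bounds [DKKZ20, GGJKK20], cryptographic hardness is known for two hidden layers [CGKM22] and for one hidden layer with biases and label noise [LZZ24].

## 2 Preliminaries

### 2.1 Networks as Signed Measures

Throughout, a *measure* is a finitely supported signed measure $\mu$ on $\mathbb S^{d-1}$ that is invariant under $w\mapsto-w$. We call its support points *neurons* and write $\mu_w$ for the mass at $w$. Define
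$$\|\mu\|=\sum_w|\mu_w|,\qquad \mu[\phi]=\sum_w\mu_w\phi(w),\qquad f_\mu(x)=\sum_w\mu_w|\langle w,x\rangle| .$$
The function $f_\mu$ is $\|\mu\|$-Lipschitz and positively homogeneous. An *example from $\mu$* is a pair $(x,f_\mu(x)+\langle\ell,x\rangle)$ with $x\sim\mathcal N(0,I)$, where $\ell$ is a fixed unknown vector called the *linear part*.

Since $\mathrm{ReLU}(z)=(|z|+z)/2$, we have $F=f_{\mu^\circ}+\langle\ell^\circ,\cdot\rangle$. Here $\mu^\circ$ has at most $2k$ neurons, $\|\mu^\circ\|\le1/2$, and $\ell^\circ=\mathbb E[F(x)x]$ has norm at most $1/2$.

The *jump* of a set $C$ of neurons is $J(C)=\sum_{w\in C}\mu_ww$. If $\langle w,x\rangle$ has the same sign for all $w\in C$, then $C$ contributes $\pm\langle J(C),x\rangle$ to $f_\mu(x)$.

### 2.2 Miscellaneous Notation

- We assume $\epsilon\le1/2$. Let $\kappa$ be the least integer with $\kappa^8\ge\max(6k,n_0)$, where $n_0$ is a large absolute constant. Set
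$$n=\kappa^8,\qquad N=dn/\epsilon .$$
Every measure below has at most $n$ neurons. We freely use that $\kappa$ and $N$ exceed any given absolute constant.
- We write $|\cdot|$ for the Euclidean norm, $P_V$ for the orthogonal projector onto $V$, and $\|q\|_1$ for the sum of the absolute values of the coefficients of a polynomial $q$.
- We count real arithmetic operations, including elementary functions, random draws and singular value decompositions.
- Every expectation is estimated by median of means on fresh examples. The full algorithm makes $N^{O(\kappa^7)}$ estimates, so at an extra cost factor of $\mathrm{poly}(N)$ they are all accurate with probability $9/10$. We condition on this event throughout.

## 3 Overview of Techniques

### 3.1 What Moments Can See

Hermite moments of order $t$ give us $\mu[q]$ for every polynomial $q$ of degree $t$. To find a neuron, we want a $q$ that is large there and vanishes at the other neurons.

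A single linear form can annihilate all but one of $r$ linearly independent neurons. So we greedily remove well-conditioned groups of $r$ neurons until the rest lie near a subspace $W$ of dimension less than $r$. Any neuron far from $W$ is then isolated by a product of $O(n/r)$ affine functions. Nearby neurons cannot be told apart cheaply, so we work with clusters and look only for those with a noticeable jump. After subtracting them, we are left with a network that essentially depends on $W$ alone.

### 3.2 What Moments Cannot See

The subspace $W$ may be invisible to all low-order moments. Suppose we have found a subspace $V$, and write $x=\xi+z$ with $\xi\in V$ and $z\in V^\perp$. Consider the *Fourier moment*
$$M(\xi,\omega)=\mathbb E_z\big[e^{\mathrm i\omega f(\xi+z)}(zz^\top-P_{V^\perp})\big].$$
If some such matrix is noticeably large, its columns point toward $W$. If they are all tiny, homogeneity implies that the law of $f(\xi+sz)$ barely changes as $s$ grows.

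We show that unless ordinary moments of a rescaled network already reveal a new direction, there is a scale $s$ at which this law is concentrated near $n^{O(\kappa)}$ points. The same must then hold at $s=1$. By the Poincaré inequality, a Lipschitz function of a Gaussian can have such a law only if it is nearly constant. So $V$ already predicts $f$.

### 3.3 Balancing Parameters

The number of points comes from applying the grouping argument a second time, with $r=\kappa$, which uses moments of order $n/\kappa=\kappa^7$. Resolving the points takes precision $N^{-O(\kappa)}$. Finding a suitable scale requires $\kappa$ disjoint bands of that width, so the overall precision is $N^{-O(\kappa^2)}$.

At this precision we can afford moments of order $\kappa^5$ in the subtraction step, which leaves $\dim W<\kappa^3$. We approximate $W$ using $O(\kappa^5)$ directions, and conditioning on them costs $N^{O(\kappa^7)}$.

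## 4 Roadmap

Section 5 collects basic tools. Section 6 shows how to list isolated clusters, and Section 7 uses the list to reduce to few dimensions. Section 8 shows how to find a new direction. Section 9 assembles the algorithm. Two proofs are deferred to Appendix A.

## 5 Additional Technical Preliminaries

Our access to moments is through the following standard estimate, proved in Appendix A.1.

**Fact 5.1.** *Suppose $\|\mu\|,|\ell|\le B$, where $B\ge1$. Given a monomial $w^\alpha$, a unit vector $v$, and numbers $m\ge0$ and $\zeta\in(0,1)$, we can estimate $\mu[w^\alpha e^{m(\langle v,w\rangle-1)}]$ to within $\zeta$ in time $\mathrm{poly}(d^{|\alpha|+1},|\alpha|,m,B/\zeta)$.*

Call a family of vectors *$\gamma$-independent* if each member is at distance at least $\gamma$ from the span of the others. The next fact is the classical maximum volume principle.

**Fact 5.2.** *A finite family of unit vectors either has $r$ members that are $\gamma$-independent, or lies within $\gamma$ of the span of fewer than $r$ of its members.*

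*Proof.* Among subfamilies $I$ of size at most $r$, choose one maximizing $\gamma^{-|I|}\mathrm{vol}(I)$, where $\mathrm{vol}(\emptyset)=1$. Deleting a member does not increase this quantity, so $I$ is $\gamma$-independent. If $|I|<r$, adding a member does not increase it either, so every vector is within $\gamma$ of $\mathrm{span}(I)$. ∎

**Lemma 5.3** (Annihilating most of a family). *Let $r\le n$ and $\beta\le N^{-10}$. For any family of at most $n$ unit vectors, there is a subspace $W$ of dimension less than $r$ with the following property. For every unit vector $y$ there are at most $n/r$ unit vectors $c_j$ such that:*

1. *$|\langle c_j,y\rangle|\ge\beta^9$ for all $j$;*
2. *all but at most $n/r$ members of the family are within $\beta^8$ of $W$ or orthogonal to some $c_j$.*

*Proof.* Remove $\beta^8$-independent groups of size $r$ for as long as possible. There are at most $n/r$ groups. By Fact 5.2, the remaining vectors are within $\beta^8$ of a subspace $W$ of dimension less than $r$.

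Fix a group $I$. We claim that $y$ is at distance at least $\beta^9$ from $\mathrm{span}(I\setminus\{w\})$ for some $w\in I$. This is clear if $\mathrm{dist}(y,\mathrm{span}\,I)\ge1/2$. Otherwise the projection of $y$ onto $\mathrm{span}\,I$ has norm at least $1/2$, so in its expansion some $w\in I$ has coefficient at least $1/(2r)$ in absolute value. For this $w$ the distance is at least $\beta^8/(2r)\ge\beta^9$.

For each group, let $c_j$ be the normalized component of $y$ orthogonal to $\mathrm{span}(I\setminus\{w\})$. Only $w$ is left over from that group. ∎

Finally, we need the quadratic case of the cover theorem of [DK20]. Appendix A.2 gives a short proof along their lines.

**Lemma 5.4** (Covering near rank-one matrices). *Given $\sigma\le1/N$ and a space $U$ of $d\times d$ matrices with $\dim U\le n$, we can compute in time $\sigma^{-O(\sqrt n)}$ a list of unit vectors that comes within $\sigma$ of every unit vector $w$ with $\mathrm{dist}_F(ww^\top,U)\le\sigma^7$.*

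## 6 Listing Isolated Clusters

In this section $\beta\le N^{-10}$ is arbitrary and $\eta=\beta^{30}$.

**Definition 6.1.** A nonempty set $C$ of neurons of $\mu$ is *$(t,\beta)$-isolated* if the following hold.

1. $C$ has diameter at most $\eta^2$ and is at distance at least $\eta^4$ from every other neuron.
2. There are unit vectors $b_1,b_2$ and at most $t$ unit vectors $c_j$ such that $|\langle b_i,w\rangle|\ge\beta$ and $|\langle c_j,w\rangle|\ge\eta$ for all $w\in C$ and all $i,j$.
3. All but at most $t$ neurons $w$ satisfy $|\langle b_i,w\rangle|\le\beta^8$ for some $i$, or $\langle c_j,w\rangle=0$ for some $j$.

We call the neurons that fail the condition in item 3 *exceptional*. They include all of $C$, so $|C|\le t$.

**Theorem 6.2** (Guarantee for ListNeurons). *Let $\sqrt n\le t\le n$ and $\|\mu\|,|\ell|\le\beta^{-t}$. Then ListNeurons$(\mu,t,\beta)$ runs in time $\beta^{-O(t)}$ and outputs at most as many unit vectors as $\mu$ has neurons. For every $(t,\beta)$-isolated set $C$ with $|J(C)|\ge\beta^t$, some output vector is within $3\beta^2$ of every point of $C$.*

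### 6.1 A Localizing Polynomial

We first construct a polynomial $q$ for which $q\cdot\mu$ behaves like a single point mass. The difficulty is that the masses inside $C$ may cancel, so we must check that multiplying by $q$ does not destroy the signal. Set $h=9000t$.

**Lemma 6.3.** *Under the hypotheses of Theorem 6.2, let $C$ be isolated with $|J(C)|\ge\beta^t$, and fix $w_0\in C$. There is a polynomial $q$ with $\deg q\le3h$ and $\|q\|_1\le\beta^{-3h}$ such that the functional $\Lambda[\phi]=\sum_{w\in C}\mu_wq(w)\phi(w)$ satisfies:*

1. *$|\Lambda[1]|\ge\beta^{6.2h}$;*
2. *$\big|\Lambda\big[\prod_{i=1}^m\langle e_i,w-w_0\rangle\big]\big|\le\eta^m|\Lambda[1]|$ for all $m$ and all unit vectors $e_1,\dots,e_m$;*
3. *$\sum_{w\notin C}|\mu_wq(w)|\le\eta|\Lambda[1]|$.*

*Proof.* Enumerate $C=\{w_1,\dots,w_c\}$ and put $\theta=\eta^9$. For a function $\psi$ on $C$, define
$$\|\psi\|_*=\max_{0\le j<c}\ \max_{|e_1|,\dots,|e_j|\le1}\ \theta^{-j}\Big|\sum_{w\in C}\mu_w\psi(w)\prod_{i=1}^j\langle e_i,w-w_i\rangle\Big| .$$

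**Claim 6.4.** *If $L$ is affine, $|\nabla L|\le1$, and $|L|\ge a\ge2\theta$ on $C$, then $\|L\psi\|_*\ge(a/2)\|\psi\|_*$.*

*Proof.* Take the $j$ and $e_i$ that attain $\|\psi\|_*$, and write $L(w)=L(w_{j+1})+\langle\nabla L,w-w_{j+1}\rangle$. The first term contributes at least $a\|\psi\|_*$. The second contributes at most $\theta\|\psi\|_*$ when $j+1<c$. When $j+1=c$ it contributes zero, because the product then vanishes on all of $C$. ∎

Start from the function $\langle J(C),w\rangle/|J(C)|$, whose $\|\cdot\|_*$ is at least $\beta^t$. Multiply it by the following factors:

- each $\langle c_j,w\rangle$;
- $1-\langle w',w\rangle$ for each exceptional $w'\notin C$, which equals $|w-w'|^2/2\ge\eta^8/2$ on $C$;
- $(\langle b_1,w\rangle\langle b_2,w\rangle)^h$.

By Claim 6.4, the product has $\|\cdot\|_*$ at least $\beta^t\theta^{2t}(\beta/2)^{2h}$. Append the fewer than $t$ factors $\langle e_i,w-w_i\rangle$ that attain this maximum, and call the result $q_1$. Then
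$$\Big|\sum_{w\in C}\mu_wq_1(w)\Big|\ge Z:=\beta^{t}\theta^{3t}\beta^{3h}=\beta^{3h+811t}.$$
Moreover $|q_1|\le4^t$ on the sphere, and $|q_1(w)|\le4^t\beta^{8h}$ at every neuron $w\notin C$.

Next choose $m\ge0$ and unit vectors $e_1,\dots,e_m$ maximizing
$$\eta^{-m}\Big|\sum_{w\in C}\mu_wq_1(w)\prod_{i=1}^m\langle e_i,w-w_0\rangle\Big| ,$$
and let $q=q_1\prod_{i}\langle e_i,w-w_0\rangle$. Since $C$ has diameter at most $\eta^2$, the displayed quantity is at most $\beta^{-t}4^t\eta^m$. So the maximum exists. It is at least $Z$, which forces $\eta^m\ge Z\beta^{2t}\ge\beta^{3.1h}$ and hence $m\le h/2$.

Part 1 follows from $|\Lambda[1]|\ge\eta^mZ$, and part 2 follows from maximality. For part 3, the sum is at most $\beta^{-t}4^t2^m\beta^{8h}\le\beta^{7h}$. Finally, $q$ is a product of at most $3h$ affine functions, each with $\|\cdot\|_1\le1+\sqrt d\le1/\beta$. ∎

### 6.2 Algorithm Specification

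**Algorithm 1: ListNeurons$(\mu,t,\beta)$**

1. Set $\zeta=\beta^{10h}$. Let $\mathcal M$ be the linear map $q\mapsto\mu[q(w)ww^\top]$ on coefficient vectors of polynomials of degree at most $3h$. Estimate $\mathcal M$ to operator error $\zeta$, and let $U$ be the span of the top $n$ left singular vectors of the estimate (or of all of them, if there are fewer).
2. Apply Lemma 5.4 to $U$ with $\sigma=\beta^4$.
3. For each listed $v$, let $g_v(w)=\exp(\beta^{-6}(\langle v,w\rangle-1))$. Estimate $\mu[w^\alpha g_v]$ to within $\zeta$ for all $|\alpha|\le3h$. Keep $v$ if some estimate is at least $2\zeta$ in absolute value.
4. Output a maximal subset of the kept vectors whose pairwise distances exceed $2\beta^2$.

### 6.3 Proof of Correctness

*Proof of Theorem 6.2.* The running time follows from Fact 5.1 and Lemma 5.4.

If $v$ is farther than $\beta^2$ from every neuron, then $|\mu[w^\alpha g_v]|\le\beta^{-t}\exp(-\beta^{-2}/2)<\zeta$, so $v$ is discarded. Thus every output is within $\beta^2$ of a neuron. By step 4, no two outputs are that close to the same neuron. This bounds the size of the list.

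Now take $C,w_0,q,\Lambda$ as in Lemma 6.3. Expanding $ww^\top$ around $w_0$ and using parts 2 and 3, we get
$$\big\|\mathcal Mq/\Lambda[1]-w_0w_0^\top\big\|_F\le2\eta+\sqrt d\,\eta^2+\eta\le4\eta .$$
Since $\mathcal M$ has rank at most $n$, we have $\mathrm{dist}_F(\mathcal Mq,U)\le2\zeta\|q\|_1\le\eta|\Lambda[1]|$. So $w_0w_0^\top$ is within $5\eta\le\sigma^7$ of $U$, and step 2 lists some $v$ with $|v-w_0|\le\beta^4$.

For this $v$ we have $g_v(w_0)\ge0.9$ and $g_v(w)=g_v(w_0)\exp(\beta^{-6}\langle v,w-w_0\rangle)$. Applying part 2 to each term of the exponential series gives
$$\big|\Lambda[g_v]-g_v(w_0)\Lambda[1]\big|\le(e^{\eta\beta^{-6}}-1)|\Lambda[1]| .$$
Together with part 3, this shows $|\mu[qg_v]|\ge|\Lambda[1]|/2$. Hence some monomial satisfies $|\mu[w^\alpha g_v]|\ge\beta^{9.2h}/2\ge3\zeta$, and $v$ is kept. Some output is within $2\beta^2$ of $v$, and therefore within $3\beta^2$ of all of $C$. ∎

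## 7 Reducing to Few Dimensions

We now subtract the part of the network that moments can see.

**Theorem 7.1** (Guarantee for Subtract). *Let $\beta\le N^{-10}$. In time $\beta^{-O(\kappa^5)}$, Subtract$(\beta)$ outputs a network $H$ of width $O(k)$ such that $F-H=f_\mu+\langle\ell,\cdot\rangle$, where $\mu$ has at most $n$ neurons, $\|\mu\|\le2$ and $|\ell|\le\beta$. Moreover, there is a subspace $W$ of dimension less than $\kappa^3$ such that*
$$|\mu[\phi]|\le2\beta\cdot\mathrm{Lip}(\phi)\quad\text{for every Lipschitz }\phi:\mathbb R^d\to\mathbb R\text{ that vanishes on }W.$$

To divide mass among the listed vectors, we use a polynomial partition of unity. Let $T_D$ be the Chebyshev polynomial of degree $D$, and define
$$R(x)=\frac{T_D\big(\frac{2n+1-4x}{2n-1}\big)}{T_D\big(\frac{2n+1}{2n-1}\big)},\qquad Q(x)=\frac{1-R(x)}{x}.$$
Then $R(0)=1$ and $|R|\le1$ on $[0,n]$. For a suitable $D=O(\sqrt n\log(1/\beta))$ we also have $|R|\le\beta^2$ on $[1/2,n]$. By Markov's inequality for polynomials, $|R'|$ and $|Q|$ are at most $2D^2/n=O(\log^2(1/\beta))$ on $[0,n]$. The coefficients of $Q$ are at most $2^{O(D)}$.

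**Algorithm 2: Subtract$(\beta)$**

1. Let $v_1,v_2,\dots$ be the at most $2k$ outputs of ListNeurons$(\mu^\circ,\kappa^5,\beta)$.
2. Let $g_l(w)=\exp(-|w-v_l|^2/(18\beta^4))$ and $g=\sum_lg_l$. Compute an estimate $\widehat m_l$ of $m_l=\mu^\circ[g_l\,Q(g)]$ to within $\beta^2$.
3. Compute an estimate $\widehat\ell$ of $\mathbb E[F(x)x]$ to within $\beta$.
4. Output $H(x)=\langle\widehat\ell,x\rangle+\sum_l\widehat m_l|\langle v_l,x\rangle|$.

*Proof of Theorem 7.1.* We first bound the running time. Expand $g_lQ(g)$ into $n^{O(D)}$ products of at most $D$ of the functions $g_{l'}$. On the sphere, each product has the form $c\,e^{m(\langle v,w\rangle-1)}$ with $0<c\le1$, $|v|=1$ and $m\le D\beta^{-4}$. By Fact 5.1, step 2 costs $\beta^{-O(\sqrt n\log n)}\le\beta^{-O(\kappa^5)}$. Step 1 is covered by Theorem 6.2.

Let $\mu=\mu^\circ-\sum_l\widehat m_l(\delta_{v_l}+\delta_{-v_l})/2$, which has at most $6k\le n$ neurons. We have $\sum_lg_l|Q(g)|=|1-R(g)|\le2$, so $\sum_l|m_l|\le1$ and $\|\mu\|\le2$.

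Let $W$ be given by Lemma 5.3 for the neurons of $\mu^\circ$, with $r=\kappa^3$. Let $\phi$ be 1-Lipschitz and vanish on $W$. Since $\mu$ is symmetric, we may replace $\phi$ by its even part. Note that $|\phi|\le1$ on the sphere. Using $\sum_lg_lQ(g)=1-R(g)$ and $g_l(w)|w-v_l|\le3\beta^2$, we obtain
$$\big|\mu[\phi]-\mu^\circ[R(g)\phi]\big|\le O\big(n\beta^2\log^2(1/\beta)\big)\le\beta/2 .$$

It remains to bound $\mu^\circ[R(g)\phi]$. Let $\eta=\beta^{30}$. Link two neurons of $\mu^\circ$ if they are at distance less than $\eta^3$, and consider the connected components. Each satisfies item 1 of Definition 6.1. Components that lie entirely within $2\beta$ of $W$ contribute at most $\beta$ in total.

Any other component $C$ contains a neuron $w_0$ with $\mathrm{dist}(w_0,W)\ge2\beta$. Then $C$ is $(\kappa^5,\beta)$-isolated: take $b_1=b_2$ along $P_{W^\perp}w_0$, and take the $c_j$ from Lemma 5.3 with $y=w_0$. There are two cases.

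- If $|J(C)|\ge\beta^{\kappa^5}$, then $g\ge1/2$ on $C$ by Theorem 6.2. So $|R(g)|\le\beta^2$ on $C$, and $C$ contributes at most $\beta^2$.
- Otherwise $|\sum_{w\in C}\mu^\circ_w|\le|J(C)|+\eta^2$. On the sphere, $R(g)\phi$ is bounded by 1 and is $\beta^{-3}$-Lipschitz. So $C$ contributes at most $\beta^{\kappa^5}+\eta^2+\eta^2\beta^{-3}\le\beta^2$.

Altogether $|\mu[\phi]|\le\beta/2+\beta+n\beta^2\le2\beta$. ∎

## 8 Finding a New Direction via Fourier Moments

From now on we fix
$$\beta=N^{-10},\qquad\eta=\beta^{30},\qquad\delta=\beta^{\kappa},\qquad\tau=\delta^{5\kappa}=N^{-50\kappa^2}.$$
Let $H,\mu,\ell,W$ come from Subtract$(\tau^5)$, and write $f=f_\mu$. We obtain examples from $\mu$ by subtracting $H$ from the labels. The function $f$ is 2-Lipschitz, $|\ell|\le\tau^5$, and
$$|\mu[\phi]|\le2\tau^5\,\mathrm{Lip}(\phi)\quad\text{whenever }\phi\text{ vanishes on }W.\tag{2}$$

Let $V\ne\mathbb R^d$ be a known subspace and put $P_\perp=P_{V^\perp}$. Throughout, $z\sim\mathcal N(0,P_\perp)$. Call a unit vector $e\in V^\perp$ *good for $V$* if
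$$|e-P_\perp w|\le1/N\quad\text{for some }w\in W\text{ with }|w|\le\tau^{-3}.$$

**Theorem 8.1** (Guarantee for FindDirections). *Suppose $\dim V=O(\kappa^5)$. In time $N^{O(\kappa^7)}$, FindDirections$(V)$ outputs at most $N^3$ unit vectors in $V^\perp$. If $\mathbb E[\mathrm{Var}(f(x)\mid P_Vx)]>\epsilon^2/100$, then at least one of them is good for $V$.*

### 8.1 Algorithm Specification

For $s\ge1$, let $A_s=P_V+sP_\perp$ and $\pi_s(w)=A_sw/|A_sw|$. Let $\mu^{(s)}$ be the measure with mass $\mu_w|A_sw|$ at $\pi_s(w)$. Then $\|\mu^{(s)}\|\le2s$, and $\mu^{(s)}[\phi]=\mu[\phi\circ A_s]$ for every positively homogeneous $\phi$ of degree one. In particular, $f_{\mu^{(s)}}(x)=f(A_sx)$.

We can simulate examples from $\mu^{(s)}$ as follows. Accept an example $(x,y)$ from $\mu$ with probability $\exp(-(s^2-1)|P_Vx|^2/2)$, and return $(sP_Vx+P_\perp x,\ sy)$. The overall acceptance probability is $s^{-\dim V}$, and the new linear part is $A_s\ell$.

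For $\xi\in V$ and $\omega\in\mathbb R$, define
$$M(\xi,\omega)=\mathbb E_z\big[e^{\mathrm i\omega f(\xi+z)}(zz^\top-P_\perp)\big].$$
Let $r_V=\sqrt{\dim V}+\sqrt{6\ln N}$ and $\mathcal D=\{(\xi,\omega):|\xi|\le r_V,\ |\omega|\le1/\tau\}$.

**Algorithm 3: FindDirections$(V)$**

1. For each power of two $s\in[1,1/\tau]$, run ListNeurons$(\mu^{(s)},\kappa^7,\beta)$. For each listed $y$ with $P_\perp y\ne0$, output $P_\perp y/|P_\perp y|$.
2. For each $(\xi,\omega)$ in a $\tau^5$-net of $\mathcal D$, estimate $M(\xi,\omega)$ to Frobenius error $\tau^3$. To do so, average $e^{\mathrm i\omega y}(P_\perp xx^\top P_\perp-P_\perp)$ over examples $(x,y)$ with $|P_Vx-\xi|\le\tau^5$.
3. Among the real and imaginary parts of all these estimates, take the longest column. If it is nonzero, normalize it and output it.

The accuracy in step 2 is achievable. On $\mathcal D$, changing the label by $O(\tau^5)(1+|\xi+z|)$, or changing $\omega$ by $\tau^5$, changes $M$ by at most $N^3\tau^4\le\tau^3/10$. This covers the error in $\xi$ and the linear part.

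The net has $\tau^{-O(\dim V+1)}$ points, and each conditioning event has probability at least $\tau^{O(\dim V+1)}$. With Theorem 6.2, this gives the running time $N^{O(\kappa^7)}$. There are at most $n\log_2(2/\tau)+1\le N^3$ outputs.

### 8.2 Large and Small Fourier Moments

**Lemma 8.2.** *If $\|M(\xi,\omega)\|_F>\tau$ somewhere on $\mathcal D$, then the output of step 3 is good.*

*Proof.* Let $f_W(x)=f(P_Wx)$. Applying (2) to $\phi(w)=|\langle w,x\rangle|-|\langle w,P_Wx\rangle|$ gives $|f(x)-f_W(x)|\le4\tau^5|x|$. So each estimate is within $2\tau^3$ of the matrix $M_W$ defined with $f_W$ in place of $f$. By Stein's identity, for any unit vector $y$,
$$M_W(\xi,\omega)\,y=P_\perp\,\mathbb E_z\big[\mathrm i\omega\,e^{\mathrm i\omega f_W(\xi+z)}\langle z,y\rangle\,\nabla f_W(\xi+z)\big].$$
The gradient lies in $W$ and has norm at most 2. Thus every real or imaginary column of $M_W$ equals $P_\perp w$ for some $w\in W$ with $|w|\le2/\tau$.

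By hypothesis, some estimate has Frobenius norm at least $\tau/2$, so the longest column has length at least $\tau/N$. After normalization its error is at most $2N\tau^2\le1/N$, and its preimage in $W$ has norm at most $2N/\tau^2\le\tau^{-3}$. ∎

**Lemma 8.3** (Scale invariance). *Suppose $\|M\|_F\le\tau$ on $\mathcal D$. Then:*

1. *for $|\xi|\le r_V$, $|\omega|\le1/\delta$ and $1\le S\le\delta^{-4\kappa}$, we have $\big|\mathbb E_ze^{\mathrm i\omega f(\xi+Sz)}-\mathbb E_ze^{\mathrm i\omega f(\xi+z)}\big|\le N^2\tau$;*
2. *$\Pr[|f(z)|>2\tau]\le2N^2\tau$.*

*Proof.* Differentiate the density of $sz$ with respect to $s$, and use $f(\xi+sz)=sf(\xi/s+z)$. This gives
$$s\,\frac{\partial}{\partial s}\,\mathbb E_ze^{\mathrm i\omega f(\xi+sz)}=\mathbb E_z\big[e^{\mathrm i\omega f(\xi+sz)}(|z|^2-\dim V^\perp)\big]=\mathrm{tr}\,M(\xi/s,s\omega).$$
On $\mathcal D$ the trace is at most $\sqrt d\,\tau$ in absolute value. Integrating over $s\in[1,S]$ proves part 1.

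For part 2, let $\varphi(\omega)=\mathbb E\,e^{\mathrm i\omega f(z)}$. The identity above gives $\omega\varphi'(\omega)=\mathrm{tr}\,M(0,\omega)$. Also $|1-\varphi(\omega)|\le2\tau$ for $|\omega|\le\tau$, since $\mathbb E|f(z)|\le2$. Hence for $|\omega|\le1/\tau$,
$$|1-\varphi(\omega)|\le2\tau+\sqrt d\,\tau\ln(\tau^{-2})\le N^2\tau .$$
Now apply the truncation inequality $\Pr[|f(z)|>2/u]\le u^{-1}\int_{-u}^u(1-\varphi(\omega))\,d\omega$ with $u=1/\tau$. ∎

### 8.3 A Scale With Few Values

The next lemma is the main step of this section.

**Lemma 8.4.** *Suppose that no output of step 1 is good. Then there are $S\in[1,\delta^{-4\kappa}]$ and sets $\mathcal A_\xi\subset\mathbb R$ of size at most $(n+1)^\kappa$ with the following property. With probability at least $1-N^{-3}$ over independent $\xi\sim\mathcal N(0,P_V)$ and $z$,*
$$\mathrm{dist}\big(f(\xi+Sz)-f(Sz),\ \mathcal A_\xi\big)\le N^2\delta/2 .$$

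*Proof.* We first cluster the neurons in a way that does not depend on the scale. For a unit vector $w$, let $\rho(w)=|P_\perp w|$. If $\rho(w)>0$, define
$$u(w)=P_\perp w/\rho(w),\qquad\Phi(w)=\big(P_Vw,\ u(w),\ \ln\rho(w)\big).$$
Link two neurons outside $V$ if their images under $\Phi$ are at distance less than $\eta^3$, and call the connected components *clusters*. Choose a representative $w_C$ of each cluster, and write $\rho_C=\rho(w_C)$ and $u_C=u(w_C)$. The *scale of $C$* is the power of two $s\ge1$ with $1/2<s\rho_C\le1$. Call $C$ *heavy* if $|J(C)|\ge\tau$, and *light* otherwise.

**Claim 8.5.** *If $s$ is the scale of $C$, then $\pi_s(C)$ satisfies item 1 of Definition 6.1 for $\mu^{(s)}$.*

*Proof.* Let $w\in C$, $x=A_sw$ and $y=\pi_s(w)$. Then $1\le|x|\le3$ and $|P_\perp x|\ge1/4$. We have
$$\Phi(w)=\big(P_Vx,\ P_\perp x/|P_\perp x|,\ \ln|P_\perp x|-\ln s\big),\qquad y=x/|x|,\qquad x=y/|A_s^{-1}y| .$$
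The denominator $|A_s^{-1}y|$ is at least $1/3$ and is 1-Lipschitz in $y$. So in neighborhoods of absolute constant radius, each of $\Phi(w)$, $x$ and $y$ is an $O(1)$-Lipschitz function of each of the others. Therefore $\pi_s(C)$ has diameter $O(n\eta^3)\le\eta^2$, and it is at distance $\Omega(\eta^3)\ge\eta^4$ from the other neurons. ∎

**Claim 8.6.** *If $C$ is heavy and has scale $s\le1/\tau$, then $\pi_s(C)$ is not $(\kappa^7,\beta)$-isolated.*

*Proof.* Suppose it is. Its jump is $A_sJ(C)$, which has norm at least $\tau\ge\beta^{\kappa^7}$. By Theorem 6.2, step 1 lists some $y$ within $3\beta^2$ of all of $\pi_s(C)$.

We next show that $\pi_s(C)$ is close to $A_sW$. Let $e$ be the unit vector along $A_sJ(C)$, and define
$$\phi(x)=\langle e,x\rangle\cdot\max\big(0,\ 1-\eta^{-4}\,\mathrm{dist}(x/|x|,\pi_s(C))\big).$$
This function is homogeneous and $2\eta^{-4}$-Lipschitz, and $\mu^{(s)}[\phi]=|A_sJ(C)|\ge\tau$ by Claim 8.5. If it vanished on $A_sW$, then (2) would give $\mu^{(s)}[\phi]\le4s\tau^5\eta^{-4}<\tau$. So some unit vector $A_sw^*$ with $w^*\in W$ is within $\eta^4$ of $\pi_s(C)$.

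Now $|w^*|\le1$ and $|y-A_sw^*|\le4\beta^2$. Also $|P_\perp y|\ge1/4$, because $|P_\perp\pi_s(w_C)|\ge1/3$. Hence $P_\perp y/|P_\perp y|$ is within $16\beta^2$ of $P_\perp w$, where $w=sw^*/|P_\perp y|\in W$ has norm at most $4/\tau$. This output is good, a contradiction. ∎

We now choose the scale $S$. By pigeonhole, there is $j\in\{0,\dots,\kappa-1\}$ such that at most $\kappa^7$ neurons have $\rho(w)\in(\delta^{4j+4},\delta^{4j}]$. Set $S=\delta^{-(4j+2)}$. Let $W_0\subseteq V^\perp$ be given by Lemma 5.3, applied inside $V^\perp$ to the family of vectors $u(w)$ with $r=\kappa$.

**Claim 8.7.** *Every heavy cluster $C$ is of one of two types:*

- **deep:** $\rho_C<\delta/S$;
- **shallow:** $\rho_C>1/(\delta S)$ *and* $\mathrm{dist}(u_C,W_0)<10\beta$.

*Proof.* Suppose $C$ is of neither type. Its scale satisfies $s\le S/\delta\le1/\tau$. We show that $\pi_s(C)$ is $(\kappa^7,\beta)$-isolated, contradicting Claim 8.6.

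*Case 1: $\delta/S\le\rho_C\le1/(\delta S)$.* Take $b_1=u_C$, take $b_2$ along $P_Vw_C$, and use no $c_j$. Since $\rho_C\le\delta$, both forms are at least $1/4$ on $\pi_s(C)$. If $\rho(w)\le\delta^{4j+4}$, then $|\langle b_1,\pi_s(w)\rangle|\le s\rho(w)\le\delta$. If $\rho(w)>\delta^{4j}$, then $|\langle b_2,\pi_s(w)\rangle|\le1/(s\rho(w))\le2\delta$. Since $2\delta\le\beta^8$, at most $\kappa^7$ neurons are exceptional.

*Case 2: $\rho_C>1/(\delta S)$ and $\mathrm{dist}(u_C,W_0)\ge10\beta$.* Take $b_1=b_2$ along $P_{W_0^\perp}u_C$, and take $c_j\in V^\perp$ from Lemma 5.3 with $y=u_C$. These forms vanish on neurons in $V$. For any other neuron and any $b\in V^\perp$,
$$\langle b,\pi_s(w)\rangle=\frac{s\rho(w)}{|A_sw|}\,\langle b,u(w)\rangle .$$
The prefactor is always at most 1, and it is at least $1/3$ at $w_C$. Items 2 and 3 of Definition 6.1 now follow from Lemma 5.3 and Claim 8.5. ∎

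Consider the event that $|\xi|,|z|\le N$ and that, for every cluster $C$,
$$|\langle u_C,z\rangle|>N^{-5}\quad\text{and}\quad|\langle\pi_S(w_C),\xi+z\rangle|>N^{-5}.$$
Both inner products are standard Gaussians, so this event has probability at least $1-N^{-3}$. Assume that it holds.

For $w\in C$ we have $|u(w)-u_C|\le n\eta^3$ and $|A_Sw-A_Sw_C|\le O(n\eta^3)|A_Sw_C|$. Therefore each of $\langle w,Sz\rangle$ and $\langle w,\xi+Sz\rangle=\langle A_Sw,\xi+z\rangle$ has constant sign on $C$. We can now account for all contributions to $f(\xi+Sz)-f(Sz)$.

- A light cluster contributes $\pm\langle J(C),\xi+Sz\rangle\pm\langle J(C),Sz\rangle$, which has absolute value at most $3NS\tau\le\delta$.
- A neuron in $V$ or in a deep heavy cluster has $|\langle w,Sz\rangle|\le2N\delta$. It contributes $\mu_w|\langle w,\xi\rangle|$, up to an error of $4N\delta|\mu_w|$.
- In a shallow heavy cluster, $|\langle w,Sz\rangle|\ge N^{-5}/(4\delta)>|\langle w,\xi\rangle|$ for every $w\in C$. So the cluster contributes exactly $\mathrm{sign}(\langle u_C,z\rangle)\,\langle J(C),\xi\rangle$. Since $10\beta N<N^{-5}$, this sign equals that of $\langle P_{W_0}u_C,z\rangle$.

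The errors total at most $n\delta+8N\delta\le N^2\delta/2$. The main terms depend on $z$ only through the cell of $P_{W_0}z$ in an arrangement of at most $n$ hyperplanes in $W_0$. There are at most $(n+1)^\kappa$ cells, and we let $\mathcal A_\xi$ be the set of resulting values. ∎

### 8.4 Proof of Correctness

*Proof of Theorem 8.1.* Suppose that no output is good. By Lemma 8.2 we have $\|M\|_F\le\tau$ on $\mathcal D$, so Lemmas 8.3 and 8.4 both apply. Put $\lambda=N^2\delta$ and
$$p(\xi)=\Pr_z\big[\mathrm{dist}(f(\xi+Sz),\mathcal A_\xi)>\lambda\big].$$
By part 2 of Lemma 8.3, we have $|f(Sz)|\le2S\tau\le\delta$ except with probability $2N^2\tau$. Hence $\mathbb E\,p(\xi)\le2N^{-3}$.

Fix $\xi$ with $|\xi|\le r_V$, and write $Y_s=f(\xi+sz)$. We transfer the concentration of $Y_S$ to $Y_1$. Let $I_1$ and $I_2$ be the open neighborhoods of $\mathcal A_\xi$ of radii $\sqrt\lambda$ and $2\sqrt\lambda$. Their lengths are at most $4(n+1)^\kappa\sqrt\lambda\le N^{-2}$.

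Let $\psi$ be the convolution of the indicator of $I_1$ with the Fejér density $\lambda(1-\cos(y/\lambda))/(\pi y^2)$. This density has mass at most $4\lambda/(\pi a)$ outside $[-a,a]$. So $0\le\psi\le1$, with $\psi\ge1-3\sqrt\lambda$ within distance $\lambda$ of $\mathcal A_\xi$ and $\psi\le2\sqrt\lambda$ outside $I_2$.

The Fourier transform $\int\psi(y)e^{-\mathrm i\omega y}\,dy$ is bounded by 1 and supported on $|\omega|\le1/\lambda$. By Fourier inversion and part 1 of Lemma 8.3,
$$|\mathbb E\psi(Y_1)-\mathbb E\psi(Y_S)|\le N^2\tau/\lambda=\tau/\delta .$$
It follows that
$$\Pr_z[Y_1\notin I_2]\le p(\xi)+5\sqrt\lambda+\tau/\delta\le p(\xi)+N^{-3}.$$

Let $\Theta(y)=\int_0^y\mathbf 1[y'\notin I_2]\,dy'$, so that $|\Theta(y)-y|\le N^{-2}$. As a function of $z$, $\Theta(Y_1)$ is 2-Lipschitz, and its gradient vanishes wherever $Y_1\in I_2$. The Gaussian Poincaré inequality gives
$$\mathrm{Var}_z(Y_1)\le2\,\mathrm{Var}_z(\Theta(Y_1))+2N^{-4}\le8\big(p(\xi)+N^{-3}\big)+2N^{-4}.$$

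Finally, $\Pr[|\xi|>r_V]\le N^{-3}$ by Gaussian concentration, and $\mathrm{Var}_z(Y_1)\le4$ for every $\xi$. Averaging over $\xi$, we conclude that $\mathbb E[\mathrm{Var}(f(x)\mid P_Vx)]\le30N^{-3}\le\epsilon^2/100$. ∎

## 9 Learning the Whole Network

**Theorem 9.1.** *Let $\epsilon\in(0,1/2]$, and let $F$ be as in (1), with unit vectors $w_i$ and $\sum_i|a_i|\le1$. Given $d,k,\epsilon$ and Gaussian examples from $F$, LearnNetwork uses $(dk/\epsilon)^{O(k^{7/8})}$ examples and time. With probability at least $9/10$, it outputs $\widehat F$ with $\|\widehat F-F\|_{L^2(\mathcal N(0,I))}\le\epsilon$.*

We cannot recognize which direction is good, so we try all of them.

**Algorithm 4: LearnNetwork**

1. Let $H$ be the output of Subtract$(\tau^5)$.
2. Build a tree of subspaces of depth at most $401\kappa^5$, with root $\{0\}$. The children of $V\ne\mathbb R^d$ are the spaces $V+\mathrm{span}(e)$, where $e$ ranges over the outputs of FindDirections$(V)$.
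3. Let $m=\lceil400/\epsilon^2\rceil$. For each node $V$, let $h_V$ be the $L^2$ projection of $F-H$ onto the polynomials of degree at most $m$ in $P_Vx$. Estimate its Hermite coefficients to get $\widehat h_V$ with $\|\widehat h_V-h_V\|_{L^2}\le\epsilon^2/100$.
4. Output $H+\widehat h_V$ for the node $V$ that maximizes $\|\widehat h_V\|_{L^2}$.

Good directions are only approximately in $P_\perp W$, so we may need more than $\dim W$ of them. The next lemma bounds their number.

**Lemma 9.2.** *Let $V_0=\{0\}$ and $V_{i+1}=V_i+\mathrm{span}(e_i)$, where each $e_i$ is good for $V_i$. Then the sequence has fewer than $401\kappa^5$ steps.*

*Proof.* Consider the operator $B_i=\tau^8I+P_WP_{V_i^\perp}P_W$ on $W$. Its determinant always lies in $[\tau^{8\dim W},2^{\dim W}]$. With $b=P_We_i$, we have $B_{i+1}=B_i-bb^\top$.

Let $w$ witness that $e_i$ is good, and put $y=P_{V_i^\perp}w$. By Cauchy–Schwarz, $b^\top B_i^{-1}b\ge\langle b,w\rangle^2/(w^\top B_iw)$. Since $\langle b,w\rangle=\langle e_i,y\rangle$, we get
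$$\frac{\det B_{i+1}}{\det B_i}=1-b^\top B_i^{-1}b\le\frac{\tau^8|w|^2+|y|^2-\langle e_i,y\rangle^2}{\tau^8|w|^2+|y|^2}\le\frac{2/N^2}{(1-1/N)^2}\le\frac1N .$$
So the number of steps is at most $\kappa^3\ln(2\tau^{-8})/\ln N<401\kappa^5$. ∎

*Proof of Theorem 9.1.* Start at the root and follow good directions for as long as one is available. By Theorem 8.1 and Lemma 9.2, we reach a node $V$ with $\mathbb E[\mathrm{Var}(f(x)\mid P_Vx)]\le\epsilon^2/100$.

The function $\mathbb E[f(x)\mid P_Vx]$ is 2-Lipschitz, so its Hermite expansion beyond degree $m$ has norm at most $2/\sqrt m\le\epsilon/10$. Since also $|\ell|\le\epsilon/10$, we get $\|F-H-h_V\|_{L^2}\le0.3\epsilon$.

Let $V'$ be the node selected in step 4. Then $\|h_{V'}\|\ge\|h_V\|-\epsilon^2/50$ and $\|h_V\|\le3$, so $\|h_{V'}\|^2\ge\|h_V\|^2-0.12\epsilon^2$. By Pythagoras, $\|F-H-h_{V'}\|^2\le0.21\epsilon^2$. The output therefore has error at most $\epsilon$.

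For the running time, Subtract costs $\tau^{-O(\kappa^5)}=N^{O(\kappa^7)}$. The tree has $N^{O(\kappa^5)}$ nodes. At each node, FindDirections costs $N^{O(\kappa^7)}$, and step 3 estimates at most $(m+1)^{401\kappa^5}$ coefficients. The total is $N^{O(\kappa^7)}=(dk/\epsilon)^{O(k^{7/8})}$. ∎

## Appendix A Deferred Proofs

### A.1 Proof of Fact 5.1

Let $P(w)=\langle T,w^{\otimes j}\rangle$, where $T$ is a symmetric tensor with $\|T\|_F\le1$. If $j$ is odd, then $\mu[P]=0$ by symmetry.

If $j$ is even, let $H_P(x)$ be the inner product of $T$ with the normalized Hermite tensor of order $j$. For unit $w$ we have $\mathbb E[|\langle w,x\rangle|H_P(x)]=c_jP(w)$, where $|c_j|=\Theta((j+1)^{-5/4})$; see [DK24, Section 3.1]. Linear functions are orthogonal to $H_P$. So for an example $(x,y)$, the quantity $yH_P(x)/c_j$ is an unbiased estimator of $\mu[P]$.

The Hermite three-term recurrence gives $\mathbb E[|x|^2H_P(x)^2]=(2j+d)\|T\|_F^2$. Since $|y|\le2B|x|$, the estimator has variance $\mathrm{poly}(j,d,B)$.

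Apply this to $P(w)=w^\alpha\langle v,w\rangle^i$. In an orthonormal basis containing $v$, this polynomial has at most $d^{|\alpha|}$ monomials, so $H_P$ can be evaluated within the stated time. Finally,
$$e^{m(\langle v,w\rangle-1)}=\sum_{i\ge0}e^{-m}\frac{m^i}{i!}\langle v,w\rangle^i .$$
The weights form a Poisson distribution, so truncating at $i=O(m+\log(2B/\zeta))$ changes the answer by at most $\zeta/2$. It suffices to estimate each remaining moment to within $\zeta/2$. ∎

### A.2 Proof of Lemma 5.4

Let $D=\lceil\sqrt n\rceil$, and call a unit vector $w$ a *target* if $\mathrm{dist}_F(ww^\top,U)\le\sigma^7$. We maintain a subspace $K$, initially $\mathbb R^d$, and repeat the following round while $\dim K\ge D$.

Choose $E\subseteq K$ of dimension $D$ and a $\sigma^7$-net of its unit sphere. Let $U_E=\{P_EX:X\in U\}$. For each net point $x$, let $B_x$ be the span of the right singular vectors of the map $y\mapsto P_{U_E^\perp}(xy^\top)$ whose singular values are at most $\sigma^3$. If $\dim B_x\le D$, add a $(\sigma/2)$-net of the unit sphere of $B_x$ to the list. Otherwise call $x$ *bad*.

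Suppose a target $w$ has $|P_Ew|\ge\sigma^2$, and let $x$ be a net point nearest to $P_Ew/|P_Ew|$. Then $\mathrm{dist}_F(xw^\top,U_E)\le2\sigma^5$, so $\mathrm{dist}(w,B_x)\le2\sigma^2$. Thus $w$ is covered unless $x$ is bad.

We claim that no $D$ bad points $x_1,\dots,x_D$ are $\sigma^2$-independent. Suppose they are. For $y_i\in B_{x_i}$ not all zero, the matrix $X=\sum_ix_iy_i^\top$ satisfies
$$\mathrm{dist}_F(X,U_E)\le D\sigma^3\max_i|y_i|<\sigma^2\max_i|y_i|\le\|X\|_F .$$
So $(y_i)_i\mapsto P_{U_E}X$ is injective on a space of dimension greater than $D^2\ge n\ge\dim U_E$. This is impossible.

By Fact 5.2, the bad points lie within $\sigma^2$ of a proper subspace of $E$. By searching the net, we can therefore find a unit vector $e\in E$ with $|\langle e,x\rangle|\le2\sigma^2$ for all bad $x$. Every target that is still uncovered satisfies $|\langle e,w\rangle|\le3\sigma^2$. We end the round by replacing $K$ with $K\cap e^\perp$.

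After at most $d$ rounds, $\dim K<D$. The vectors $e$ from different rounds are orthonormal, so every uncovered target is within $3\sqrt d\,\sigma^2\le\sigma/4$ of $K$. Adding a $(\sigma/2)$-net of the unit sphere of $K$ completes the list. Each round takes time $\mathrm{poly}(d)\,\sigma^{-O(D)}$, and $d\le1/\sigma$. ∎
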